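\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}

\title{On limits of surfaces of prime degree in $\mP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smooth surfaces of degree $d\geq 5$ in $\mP^3$ can specialize to a surface
whose canonical model does not lie in $\mP^3$. Mori found such limits for
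composite $d$, and Horikawa for $d=5$. We construct them for every $d$ such
that $(d-1)(d-2)$ is not squarefree. This covers more than five sevenths of
the primes, including $11,19,47,83$ and infinitely many other primes
congruent to $3$ modulo $4$. The families are weighted complete
intersections in cones over a series of six-dimensional affine key varieties.
\end{abstract}

\maketitle
\tableofcontents

2020 \textit{Mathematics subject classification}: 14J10, 14J29, 14J70.

\section{\textbf{Introduction}}

\subsection{Background}

The ground field is $\mC$.

Mori \cite{Mo} observed that smooth hypersurfaces of composite degree $ab$
specialize to cyclic covers of degree $b$ of hypersurfaces of degree $a$.
He asked whether, in dimension at least $3$, every smooth limit of
hypersurfaces of prime degree is a hypersurface. Ottem and Schreieder
\cite{OS} proved this for quintics, and for septic $3$-folds.

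In dimensions $1$ and $2$ the situation is different, and the problem is to
find the prime degrees in which other limits exist. For plane curves,
DeVleming and Stapleton \cite{DS} constructed them when the degree is a
Markov number greater than $2$, and excluded them in degree $7$. For
surfaces, the classical example is due to Horikawa \cite{Ho}: quintics
specialize to surfaces whose canonical system has a base point and maps them
onto a quadric cone. Griffin \cite{Gr} gave equations for this family.
Recently DeVleming, Li and Torres \cite[Thm.~6.15]{DLT} found a smooth limit
of complete intersections of type $(3,7)$ in $\mP^4$ which is not a complete
intersection.

This paper is about surfaces in $\mP^3$. We know of no earlier example in
which their degree is a prime congruent to $3$ modulo $4$.

\subsection{Exotic limits}

A surface in $\mP^3$ may acquire Du Val singularities, and its minimal
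resolution is then a smooth limit of hypersurfaces for a trivial reason. So
we state the problem for canonical models.

\begin{defn}
Let $d\geq5$. An \textit{exotic limit of degree $d$} is an irreducible
projective surface $X_0$ such that
\begin{enumerate}
\item $X_0$ has at worst Du Val singularities and $K_{X_0}$ is ample,
\item $X_0$ is a fiber of a flat projective family over a smooth connected
curve whose other fibers are smooth surfaces of degree $d$ in $\mP^3$, and
\item $X_0$ is not isomorphic to a surface in $\mP^3$.
\end{enumerate}
\end{defn}

The minimal resolution of an exotic limit is not birational to any surface in
$\mP^3$ with at worst Du Val singularities, since such a surface would be its
canonical model. By Theorem \ref{thm:simres}, it is nevertheless the central
fiber of a smooth proper holomorphic family whose other fibers are smooth
surfaces of degree $d$. If $X_0$ is singular, we do not claim that this smooth
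family is projective over its base.

Our limits depend on three integers $a,k,e$ with $d=a^2k+e$. The table lists
some of those of prime degree. Its first row has the invariants of Horikawa's
surface.

\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$d$ & $a$ & $k$ & $e$ & $\Sing X_0$\\
\hline\hline
$5$ & $2$ & $1$ & $1$ & $\emptyset$\\ \hline
$11$ & $3$ & $1$ & $2$ & $3A_1$\\ \hline
$19$ & $3$ & $2$ & $1$ & $4A_1$\\ \hline
$47$ & $3$ & $5$ & $2$ & $11A_1$\\ \hline
$83$ & $3$ & $9$ & $2$ & $19A_1$\\ \hline
$151$ & $5$ & $6$ & $1$ & $24A_3$\\ \hline
\end{tabular}
\end{center}

\subsection{Main result}

\begin{thm}[Existence theorem]\label{thm:main}
Let $e\in\{1,2\}$, let $a>e$ and $k\geq1$ be integers, and set $d=a^2k+e$.
Then there is an exotic limit $X_0$ of degree $d$ with the following
properties.
\begin{enumerate}
\item The limit on $X_0$ of the system of plane sections has exactly one base
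point $\mathsf p$, and maps $X_0$ dominantly to a surface of degree $a$ in
$\mP^3$.
\item The point $\mathsf p$ is a smooth point of $X_0$ if $e=1$, and an
$A_1$-singularity if $e=2$.
\item If $a=2$, then $X_0$ is smooth. If $a\geq3$, then the singular locus of
$X_0\setminus\{\mathsf p\}$ consists of $ke(a-e)$ points of type $A_{a-2}$.
\end{enumerate}
\end{thm}

The case $a=2$ is a direct extension of the example of Horikawa and Griffin.
The main point is the case $a\geq3$. It gives primes congruent to $3$ modulo
$4$, and it allows $e=2$, where the base point is a node.

\begin{cor}\label{cor:main}
Let $d\geq5$. If $d$ is composite or $(d-1)(d-2)$ is not squarefree, then
there is an exotic limit of degree $d$. The primes which are degrees of exotic
limits have lower density greater than $5/7$ among all primes, and greater
than $3/7$ among the primes congruent to $3$ modulo $4$.
\end{cor}

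\subsection{Structure of the paper}

Section \ref{sec:prelim} contains a transversality lemma and a criterion for
a limit to be exotic. In Section \ref{sec:key} we construct the key variety
$\Sigma$ and find the singularities of a divisor $\Sigma_0$ on it. In Section
\ref{sec:exist} we cut out the family of surfaces and prove Theorem
\ref{thm:main} and Corollary \ref{cor:main}.

\subsection{Flow of the construction}

We begin as Mori does, with an equation $t^ay=g$ where $g$ is a form of degree
$a$. We take $g=x_0^a-PQ$ with $\deg P=e$. For any $v$ and $r$, the expression
\[
(x_0v+Qr)^a-gv^a
\]
is divisible by $Q$. If $v$ has degree $ak$, the quotient has degree $a^2k+e$.
So a surface of this degree is residual to $\{Q=0\}$ in a surface of the
composite degree $a(ak+1)$.

To control the limit of the residual surface, we treat $P,Q,v,r$ as
independent coordinates. This is the method of key varieties; see \cite{R2}
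and \cite{Tak}. For $a=2$ the resulting equations are those of the
extrasymmetric format of Dicks and Reid \cite{R1}. For every $a$ we get a
six-dimensional affine variety which, outside a surface, is covered by five
copies of $\mC^*\times\mA^5$. The proof is carried out in these charts.

\subsection{Remaining cases}

We do not obtain a complete list of the degrees of exotic limits. The theorem
says nothing about primes $d$ with $(d-1)(d-2)$ squarefree. Those between $5$
and $100$ are $7,23,31,43,59,67,71,79$. Nor do we answer Mori's question in
dimension at least $3$.

\vspace{5pt}

\noindent\textbf{Notation and Conventions}
\begin{itemize}
\item \textit{Forms}: A form is a homogeneous polynomial in
$x=(x_0,x_1,x_2,x_3)$.
\item \textit{Principal open sets}: For a function $h$ on $\Sigma$, we write
$\Sigma(h):=\{h\neq0\}$.
\item \textit{$A_n$-singularity}: The analytic germ
$\{\xi_1\xi_2+\xi_3^{n+1}=0\}\subset\mC^3$, where $n\geq1$.
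\end{itemize}

\section{\textbf{Preliminaries}}\label{sec:prelim}

\subsection{Miscellaneous results}

The first result is used only to interpret exotic limits as smooth limits.

\begin{thm}[Brieskorn, Tjurina; see {\cite[Thm.~4.28]{KM}}]\label{thm:simres}
Let $\sX\to\Delta$ be a proper flat holomorphic family of surfaces over a disc.
Assume that $X_0$ has at worst Du Val singularities and that the other fibers
are smooth. After shrinking $\Delta$ and making a finite base change, there is
a proper morphism $\sX'\to\sX$ such that $\sX'$ is smooth over $\Delta$ and
$X'_t\to X_t$ is the minimal resolution for every $t$.
\end{thm}

\begin{lem}\label{lem:bertini}
Let $S$ be a reduced scheme of finite type, $\xi\colon S\to\mA^4\setminus\{0\}$
a morphism, and $h_1,\dots,h_m$ regular functions on $S$. Let $F_1,\dots,F_m$
be general forms of given positive degrees, and let $S'\subset S$ be the common
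zero locus of the functions $h_j-F_j\circ\xi$.
\begin{enumerate}
\item Either $S'=\emptyset$ or $\dim S'\leq\dim S-m$.
\item If $S$ is smooth, then the differentials of these $m$ functions are
linearly independent at every point of $S'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda$ be the vector space of tuples $(F_1,\dots,F_m)$, and let
$I\subset S\times\Lambda$ be the zero locus of the map
$(h_j-F_j\circ\xi)_j\colon S\times\Lambda\to\mA^m$. Evaluation at a nonzero
point of $\mA^4$ is a surjection $\Lambda\to\mC^m$. Hence $I\to S$ is a bundle
of affine spaces of dimension $\dim\Lambda-m$. Since $S'$ is a general fiber of
$I\to\Lambda$, we get (1).

If $S$ is smooth, then $S\times\Lambda\to\mA^m$ is a submersion and $I$ is
smooth. By generic smoothness, $I\to\Lambda$ is a submersion along its general
fiber. This is equivalent to (2).
\end{proof}

\subsection{A criterion for exotic limits}

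\begin{prop}\label{prop:criterion}
Let $\pi\colon\sX\to\Delta$ be a flat projective morphism to a smooth connected
curve, $0\in\Delta$ a point, and $\sL$ a relatively ample line bundle. Set
$L:=\sL|_{X_0}$. Assume the following.
\begin{enumerate}
\item For $t\neq0$, the pair $(X_t,\sL|_{X_t})$ is a smooth surface of degree
$d\geq5$ in $\mP^3$ with its hyperplane bundle.
\item $X_0$ has at worst Du Val singularities.
\item There are linearly independent sections $x_0,\dots,x_3\in H^0(X_0,L)$
and a nonzero form $g$ of degree less than $d$ such that $g(x)=0$ on $X_0$.
\end{enumerate}
Then $X_0$ is an exotic limit of degree $d$.
\end{prop}

\begin{proof}
The sheaf $\pi_*\sO_{\sX}$ is a finite torsion free $\sO_\Delta$-algebra of
rank one, so it equals $\sO_\Delta$. Hence $X_0$ is connected. It is normal, so
it is irreducible.

The fibers are Gorenstein, and the line bundle
$\omega_{\sX/\Delta}\otimes\sL^{4-d}$ is trivial on $X_t$ for $t\neq0$. By
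semicontinuity, both this bundle and its inverse have nonzero sections on
$X_0$. Thus $\omega_{X_0}\simeq L^{d-4}$. In particular $K_{X_0}$ is ample and
$K_{X_0}^2=d(d-4)^2$.

Suppose that $X_0$ is a surface of degree $d'$ in $\mP^3$, with hyperplane
bundle $H$. Then $d'\geq5$ and $d'(d'-4)^2=d(d-4)^2$, so $d'=d$. Hence
$H\otimes L^{-1}$ is a torsion line bundle. By the Lefschetz theorem, every
surface in $\mP^3$ is simply connected, so $L\simeq H$. Then $x_0,\dots,x_3$ is
a basis of $H^0(X_0,H)$, and it satisfies no relation of degree less than $d$.
This contradicts (3).
\end{proof}

\begin{cor}[Mori \cite{Mo}]\label{cor:mori}
There is an exotic limit of every composite degree $d\geq6$.
\end{cor}

\begin{proof}
Write $d=ab$ with $a,b\geq2$, and take general forms $g$ and $f$ of degrees $a$
and $d$. Apply Proposition \ref{prop:criterion} to the family
$\{ty=g,\ y^b=f\}\subset\mP(1^4,a)\times\mA^1$ near $t=0$. Its central fiber is
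a smooth cyclic cover of the surface $\{g=0\}$.
\end{proof}

\section{\textbf{The key variety}}\label{sec:key}

In this section we fix an integer $a\geq2$.

\subsection{Construction of the key variety}

\begin{defn}
Let $t,w,u,v,y,q$ be independent variables. Define elements $r,z_0,\dots,z_a$
of the field $\mC(t,w,u,v,y,q)$ by
\begin{align}
qr&=tu-wv,\label{eq:r}\\
qz_i&=w^{a-i}u^i-t^{a-i}v^iy\qquad(0\leq i\leq a).\label{eq:z}
\end{align}
Let $R$ be the $\mC$-subalgebra generated by $t,w,u,v,y,q,r,z_0,\dots,z_a$. The
\textit{key variety} is $\Sigma:=\Spec R$. It is irreducible of dimension $6$.
We denote by $\Sigma_0$ the closed subscheme $\{t=0\}$.
\end{defn}

\begin{lem}\label{lem:rel}
For $0\leq i\leq a-1$, we have
\begin{align}
tz_{i+1}-vz_i&=rw^{a-1-i}u^i,\label{eq:t}\\
wz_{i+1}-uz_i&=ryt^{a-1-i}v^i.\label{eq:w}
\end{align}
For $0\leq i<j\leq a-1$, we have
\begin{equation}\label{eq:quad}
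z_{i+1}z_j-z_iz_{j+1}
=yr^2(tw)^{a-1-j}(uv)^i\sum_{l=0}^{j-i-1}(tu)^l(wv)^{j-i-1-l}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:z}, the left hand sides of \eqref{eq:t} and \eqref{eq:w},
multiplied by $q$, are
\[
w^{a-1-i}u^i(tu-wv)\quad\text{and}\quad yt^{a-1-i}v^i(tu-wv).
\]
Multiply the left hand side of \eqref{eq:quad} by $q^2$. The terms of degree
$0$ and $2$ in $y$ cancel, and what remains is
\[
y(tw)^{a-1-j}(uv)^i(tu-wv)\bigl((tu)^{j-i}-(wv)^{j-i}\bigr).
\]
The three formulas now follow from \eqref{eq:r}.
\end{proof}

We will not need to know whether these relations generate the ideal of
$\Sigma$.

\subsection{Charts of the key variety}

\begin{prop}\label{prop:charts}
Each of the following five open sets is isomorphic to $\mC^*\times\mA^5$. The
coordinate on $\mC^*$ is the inverted function, and the coordinates on $\mA^5$
are as in the table.
\begin{center}
\begin{tabular}{|c|c|}
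\hline
open set & coordinates on $\mA^5$\\
\hline\hline
$\Sigma(q)$ & $t,\ w,\ u,\ v,\ y$\\ \hline
$\Sigma(t)$ & $w,\ v,\ q,\ r,\ z_0$\\ \hline
$\Sigma(v)$ & $t,\ u,\ q,\ r,\ z_a$\\ \hline
$\Sigma(z_0)$ & $t,\ w,\ r,\ y,\ z_1$\\ \hline
$\Sigma(z_a)$ & $u,\ v,\ r,\ y,\ z_{a-1}$\\ \hline
\end{tabular}
\end{center}
\end{prop}

\begin{proof}
It is enough to show that the six functions in a row, together with the inverse
of the first, generate the localization of $R$. They are then algebraically
independent, since $\dim\Sigma=6$. For $\Sigma(q)$ this holds by definition.

On $\Sigma(t)$ we have
\begin{equation}\label{eq:chart-t}
u=\frac{wv+qr}{t},\qquad y=\frac{w^a-qz_0}{t^a},
\end{equation}
and \eqref{eq:t} gives $z_1,\dots,z_a$ in turn. On $\Sigma(v)$ we have
\begin{equation}\label{eq:chart-v}
w=\frac{tu-qr}{v},\qquad y=\frac{u^a-qz_a}{v^a},
\end{equation}
and \eqref{eq:t} gives $z_{a-1},\dots,z_0$ in turn. On $\Sigma(z_0)$ we have
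\[
q=\frac{w^a-t^ay}{z_0},\qquad v=\frac{tz_1-rw^{a-1}}{z_0},\qquad
u=\frac{wz_1-ryt^{a-1}}{z_0},
\]
and \eqref{eq:quad} with $i=0$ gives $z_2,\dots,z_a$ in turn. On $\Sigma(z_a)$
we have
\begin{equation}\label{eq:chart-z}
q=\frac{u^a-v^ay}{z_a},\qquad t=\frac{vz_{a-1}+ru^{a-1}}{z_a},\qquad
w=\frac{uz_{a-1}+ryv^{a-1}}{z_a},
\end{equation}
and \eqref{eq:quad} with $j=a-1$ gives $z_{a-2},\dots,z_0$ in turn.
\end{proof}

Let $\Gamma:=\{q=t=v=z_0=z_a=0\}\subset\Sigma_0$ be the complement of the five
charts.

\begin{lem}\label{lem:gamma}
We have $\dim\Gamma\leq2$. At a point of $\Gamma$ with $r=y=0$, all the
generators of $R$ vanish.
\end{lem}

\begin{proof}
On $\Gamma$, formula \eqref{eq:z} with $i=0$ and $i=a$ gives $w=u=0$. If
$a\geq3$, then \eqref{eq:quad} with $j=i+1$ gives $z_j^2=z_{j-1}z_{j+1}$ for
$1\leq j\leq a-1$. Starting from $z_0=0$, we find that all the $z_j$ vanish. If
$a=2$, then \eqref{eq:quad} gives $z_1^2=yr^2$. In both cases a point of
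$\Gamma$ is determined by $(r,y)$ up to finitely many choices, and both
assertions follow.
\end{proof}

\subsection{Singularities of $\Sigma_0$}

Inside the chart $\Sigma(z_a)$, we set
\[
\Gamma':=\{u=v=z_{a-1}=r=0\},\qquad
T:=\begin{cases}
\{u=v=z_{a-1}=0,\ r\neq0\}&\text{if }a\geq3,\\
\emptyset&\text{if }a=2.
\end{cases}
\]
Both sets lie in $\Sigma_0$ by \eqref{eq:chart-z}. We also set
\[
N:=\Gamma\cup\Gamma',\qquad U:=\Sigma_0\setminus(N\cup T).
\]

\begin{prop}\label{prop:strata}
The following assertions hold.
\begin{enumerate}
\item $U$ is a smooth open subscheme of $\Sigma_0$ of dimension $5$, and
$\dim N\leq2$.
\item If $a\geq3$, then $T\simeq(\mC^*)^2\times\mA^1$ with coordinates
$z_a,r,y$. The other generators of $R$ vanish on $T$. Near $T$, the divisor
$\Sigma_0$ is defined in $\Sigma(z_a)$ by
\[
(v/r)\,z_{a-1}+u^{a-1}=0.
\]
\end{enumerate}
\end{prop}

\begin{proof}
The function $t$ is a coordinate on each of $\Sigma(q)$, $\Sigma(v)$ and
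$\Sigma(z_0)$, so $\Sigma_0$ is smooth there. By \eqref{eq:chart-z},
$\Sigma_0\cap\Sigma(z_a)$ is the hypersurface $vz_{a-1}+ru^{a-1}=0$. The
singular locus of this hypersurface is $\Gamma'\cup T$. Thus $U$ is the smooth
locus of $\Sigma_0\setminus\Gamma$. Together with Lemma \ref{lem:gamma}, this
proves (1).

On $T$ we have $q=t=w=0$ by \eqref{eq:chart-z}. Since $a\geq3$, the right hand
side of \eqref{eq:quad} with $j=a-1$ vanishes when $u=v=0$. Hence
$z_iz_a=z_{i+1}z_{a-1}=0$ on $T$ for $i\leq a-2$. This proves (2).
\end{proof}

\section{\textbf{Existence theorem}}\label{sec:exist}

In this section $a,k,e$ and $d=a^2k+e$ are as in Theorem \ref{thm:main}.

\subsection{Sections of the key variety}

We give degrees to the six independent variables as follows. Then $r$ and the
$z_i$ are homogeneous by \eqref{eq:r} and \eqref{eq:z}, so $R$ is graded.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c||c|c|}
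\hline
$t$ & $w$ & $u$ & $v$ & $y$ & $q$ & $r$ & $z_i$\\
\hline
$0$ & $1$ & $ak+1$ & $ak$ & $a$ & $a-e$ & $a(k-1)+e+1$ & $e+iak$\\
\hline
\end{tabular}
\end{center}
Every generator except $t$ has positive degree. Note that $\deg z_0=e$,
$\deg z_a=d$ and $\deg r\geq e+1$.

We add three variables $x_1,x_2,x_3$ of degree $1$, and we set $x_0:=w$. Let
$P,Q,V,G,F$ be general forms of degrees
\[
e,\qquad a-e,\qquad ak,\qquad a(k-1)+e+1,\qquad d,
\]
respectively.

\begin{defn}
Let $\sC\subset\Sigma\times\mA^3$ be the closed subscheme defined by the five
homogeneous equations
\begin{equation}\label{eq:five}
z_0=P(x),\quad q=Q(x),\quad v=y^k+V(x),\quad r=G(x),\quad z_a=F(x).
\end{equation}
Its coordinate ring $\mC[\sC]$ is graded, with $\mC[t]$ in degree $0$. We set
$\sX:=\Proj\mC[\sC]$. This scheme is projective over $\mA^1=\Spec\mC[t]$. We
denote the fibers of $\sC$ and $\sX$ over $t$ by $\sC_t$ and $X_t$.
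\end{defn}

We will use the following remark several times. Suppose that a homogeneous
localization of $\mC[\sC]$ contains a unit $s$ of degree $1$. Then it is the
ring of Laurent polynomials in $s$ over its part of degree $0$. Hence the
corresponding open set of $\sX$ is isomorphic to the slice $\{s=1\}$, and
$\sO_{\sX}(1)$ is invertible on it.

\begin{prop}\label{prop:general}
Over $\mA^1\setminus\{0\}$, the sections $x_0,\dots,x_3$ identify $\sX$ with a
hypersurface of degree $d$ in $\mP^3\times(\mA^1\setminus\{0\})$. All but
finitely many of its fibers are smooth surfaces.
\end{prop}

\begin{proof}
We use the chart $\Sigma(t)$. By \eqref{eq:chart-t}, the first four equations
of \eqref{eq:five} eliminate the coordinates $z_0,q,r,v$, with
\[
v=\Bigl(\frac{x_0^a-PQ}{t^a}\Bigr)^k+V.
\]
By \eqref{eq:z} and \eqref{eq:chart-t}, we have
$t^aqz_a=(wv+qr)^a-v^a(w^a-qz_0)$. So the fifth equation becomes
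\begin{equation}\label{eq:hyp}
Pv^a+\sum_{i=1}^a\binom ai(x_0v)^{a-i}Q^{i-1}G^i=t^aF.
\end{equation}
It is homogeneous of degree $d$ in $x$, with coefficients in $\mC[t,t^{-1}]$.
The left hand side does not involve $F$, so $X_1$ is smooth for general $F$.
The last assertion follows since smoothness is an open condition.
\end{proof}

\subsection{The central fiber away from the base locus}

Let $X_0^\circ\subset X_0$ and $\sC_0^\circ\subset\sC_0$ be the open sets where
$x\neq0$. They are covered by the sets where some $x_j$ is a unit. Hence
$\sC_0^\circ\to X_0^\circ$ is a locally trivial $\mC^*$-bundle.

\begin{prop}\label{prop:away}
The scheme $X_0^\circ$ is a surface, and $\sC_0^\circ$ is disjoint from
$N\times\mA^3$. If $a=2$, then $X_0^\circ$ is smooth. If $a\geq3$, then its
singular locus consists of $ke(a-e)$ points of type $A_{a-2}$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:bertini} to the functions $z_0,\,q,\,v-y^k,\,r,\,z_a$,
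with $\xi=x$. As $S$ we take the open set $\{x\neq0\}$ in each of
$N\times\mA^3$, $U\times\mA^3$ and $T\times\mA^3$.

Since $\dim(N\times\mA^3)\leq5$, its intersection with $\sC_0^\circ$ is finite.
This intersection is invariant under $\mC^*$, which acts freely on
$\sC_0^\circ$. So it is empty.

The scheme $U\times\mA^3$ is smooth of dimension $8$. Hence $\sC_0^\circ$ is
smooth of dimension $3$ over $U$, and $X_0^\circ$ is a smooth surface at the
corresponding points. This finishes the proof for $a=2$.

Let $a\geq3$, and let $\mathsf t$ be a point of
$\sC_0^\circ\cap(T\times\mA^3)$. After rescaling, $x_j(\mathsf t)=1$ for some
$j$. The five equations \eqref{eq:five} have independent differentials on the
smooth $6$-fold $T\times\mA^3$, so they cut out a smooth curve on it. Near
$\mathsf t$ this curve is the $\mC^*$-orbit of $\mathsf t$, and $x_j-1$ is a
local coordinate on the orbit. Therefore the nine functions consisting of
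\[
v/r,\qquad z_{a-1},\qquad u,\qquad x_j-1
\]
and the five equations form a system of analytic coordinates on
$\Sigma(z_a)\times\mA^3$ at $\mathsf t$. By Proposition \ref{prop:strata} (2),
the slice $\sC_0\cap\{x_j=1\}$ is the germ
$\{(v/r)z_{a-1}+u^{a-1}=0\}\subset\mC^3$. This is an $A_{a-2}$-singularity.

By Proposition \ref{prop:strata} (2) again, these singular points are the
solutions of
\[
x_0=P(x)=Q(x)=0,\qquad y^k=-V(x),\qquad r=G(x)\neq0,\qquad z_a=F(x)\neq0.
\]
The first three equations define $e(a-e)$ distinct points of $\mP^3$. The
general forms $V,G,F$ vanish at none of them. So there are $ke(a-e)$ solutions.
\end{proof}

\subsection{Singularity of the central fiber at the base point}

\begin{prop}\label{prop:base}
The sections $x_0,\dots,x_3$ have exactly one common zero $\mathsf p$ on $X_0$.
The function $u/v$ is a unit of degree $1$ near $\mathsf p$. The scheme $X_0$
is a smooth surface at $\mathsf p$ if $e=1$, and has an $A_1$-singularity at
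$\mathsf p$ if $e=2$.
\end{prop}

\begin{proof}
At a point of $\sC_0$ with $x=0$, the equations \eqref{eq:five} give
\[
w=z_0=q=r=z_a=0,\qquad v=y^k.
\]
If $y=0$, then all the generators vanish by Lemma \ref{lem:gamma}, and we get
no point of $X_0$. If $y\neq0$, then $v\neq0$, and $u^a=v^ay\neq0$ by
\eqref{eq:z}. So $u/v$ is a unit of degree $1$, and we may work on the slice
$\{u=v\}$ in the chart $\Sigma(v)\times\mA^3$.

The locus $\{t=0,\ u=v\}$ in this chart has the coordinates
$v,q,r,z_a,x_1,x_2,x_3$. By \eqref{eq:chart-v} and \eqref{eq:t}, on this locus
we have
\begin{equation}\label{eq:local}
x_0=w=-\frac{qr}{v},\qquad y=1-\frac{qz_a}{v^a},\qquad
z_0=-\frac{rw^{a-1}}{v}.
\end{equation}
It follows that the only solution of \eqref{eq:five} with $x=0$ is the point
\[
\mathsf p:\qquad v=1,\qquad q=r=z_a=x_1=x_2=x_3=0.
\]

The differentials of $x_0$ and $y$ vanish at $\mathsf p$ by \eqref{eq:local}.
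Hence the Jacobian matrix of
\[
v-y^k-V(x),\qquad q-Q(x),\qquad r-G(x),\qquad z_a-F(x)
\]
with respect to $v,q,r,z_a$ is the identity at $\mathsf p$. By the implicit
function theorem, these four equations express $v,q,r,z_a$ as holomorphic
functions of $x_1,x_2,x_3$.

The function $x_0$ vanishes at the origin, so $r=G(x)$ vanishes to order at
least $\deg G\geq e+1$. By \eqref{eq:local}, the functions $x_0$ and $z_0$ then
also vanish to order at least $e+1$. Therefore the remaining equation
$P(x)-z_0=0$ reads
\begin{equation}\label{eq:germ}
P(0,x_1,x_2,x_3)+(\text{terms of order}\geq e+1)=0.
\end{equation}
The first term is a nonzero linear form if $e=1$, and a nondegenerate quadratic
form if $e=2$. The assertion follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Delta\subset\mA^1$ consist of $0$ and of those $t\neq0$ for which $X_t$
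is a smooth surface. It is open by Proposition \ref{prop:general}. We restrict
$\sX$ to $\Delta$ and check the assumptions of Proposition
\ref{prop:criterion}.

Near every point of $\sX$, one of $x_0,\dots,x_3,u/v$ is a unit of degree $1$.
Hence $\sL:=\sO_{\sX}(1)$ is a line bundle, and it is relatively ample. By
Propositions \ref{prop:away} and \ref{prop:base}, $X_0$ is a surface whose
singularities are the Du Val singularities listed in the theorem.

The family is flat over $\Delta\setminus\{0\}$ by Proposition
\ref{prop:general}. Consider a point of $\sC_0$ over $X_0$. It lies in the
product of $\mA^3$ and one of the five charts, which is smooth of dimension
$9$. There the five equations \eqref{eq:five} and $t$ cut out $\sC_0$, which
has dimension $3$. So these six functions form a regular sequence, and $t$ is
not a zero divisor on $\sC$ at this point. Thus $\sX$ is flat over $\Delta$.

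It remains to find the image of $X_0$ in $\mP^3$. Set $g:=x_0^a-PQ$ and
$Z:=\{g=0\}\subset\mP^3$. By \eqref{eq:z} with $i=0$, we have $g=t^ay$ on
$\sC$. So $g$ vanishes on $X_0$. The plane section $Z\cap\{x_0=0\}$ is a
reduced curve of degree $a$, since $P$ and $Q$ are general. Hence $Z$ is a
reduced surface of degree $a\geq2$, and $Z\cap\{x_0\neq0\}$ is dense in $Z$.

Let $x$ satisfy $g(x)=0$ and $x_0\neq0$. Then $Q(x)\neq0$. In the chart
$\Sigma(q)$ with $t=0$, the equations \eqref{eq:five} say that $g=0$, $q=Q$,
$v=y^k+V$, and
\[
x_0(y^k+V)+QG=0,\qquad u^a=y(y^k+V)^a+QF.
\]
We can solve the first of these for $y$, and then the second for $u$. So the
image of $X_0$ is dense in $Z$. Since $Z$ is not contained in a plane, the
sections $x_0,\dots,x_3$ are linearly independent on $X_0$.

They satisfy the relation $g=0$ of degree $a<d$. Hence $X_0$ is an exotic limit
by Proposition \ref{prop:criterion}. They also span the limit of the system of
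plane sections, so (1) follows from the above and Proposition \ref{prop:base}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Corollary \ref{cor:mori}, we may assume that $d$ is prime. The integers
$d-1$ and $d-2$ are coprime. So there are a prime $\ell$ and $e\in\{1,2\}$ such
that $\ell^2$ divides $d-e$. If $e=2$, then $\ell$ is odd. In both cases
$\ell>e$, and Theorem \ref{thm:main} applies with $a=\ell$.

Thus a prime $d\geq5$ is the degree of an exotic limit if $d\equiv1\pmod 4$, or
if $d\equiv1,2\pmod{\ell^2}$ for an odd prime $\ell$. By the prime number
theorem for arithmetic progressions, the primes congruent to $3$ modulo $4$
which satisfy none of these congruences for $\ell=3,5,7,11$ have relative
density
\[
\prod_{\ell=3,5,7,11}\Bigl(1-\frac{2}{\ell(\ell-1)}\Bigr)
=\frac47\cdot\frac{54}{55}<\frac47
\]
among the primes congruent to $3$ modulo $4$. Their density among all primes is
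therefore less than $2/7$.
\end{proof}

\begin{rem}
For $d=11$, the family \eqref{eq:hyp} is
\[
Pv^3+3x_0^2Gv^2+3x_0QG^2v+Q^2G^3=t^3F,\qquad v=\frac{x_0^3-PQ}{t^3}+V,
\]
where $Q,P,V,G,F$ are general forms of degrees $1,2,3,3,11$. Its limit is a
surface with three nodes. It lies in $\mP(1^4,3,4,5,8)$ with coordinates
$x_0,\dots,x_3,y,u,z_1,z_2$.
\end{rem}

\begin{rem}
The construction makes sense for every $e$ with $1\leq e<a$. For $e\geq3$,
equation \eqref{eq:germ} shows that $X_0$ has multiplicity $e$ at $\mathsf p$,
so this point is not a Du Val singularity. This is the only place where we use
$e\leq2$.
\end{rem}

\end{document}
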